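# The Mackey formula for Lusztig induction: disconnected groups and symmetric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Mackey formula for a connected reductive group over $\mathbb F_q$ was proved by Bonnafé and Michel for $q>2$, and recently by Cotner for all $q$. We prove two generalizations. The first is the Mackey formula for every reductive group, connected or not, with no condition on the field or the component group. The second is a Mackey formula for symmetric spaces in odd characteristic. It computes the multiplicity of a character Lusztig-induced from any rational Levi subgroup, extending Lusztig's 1990 formula for maximal tori.

## 1. Introduction

### 1.1. The formula

Let $G$ be a reductive group over $\overline{\mathbb F}_p$, not necessarily connected. Let $F$ be a Steinberg endomorphism of $G$: some power $F^d$ is the Frobenius map of an $\mathbb F_{q^d}$-structure, where $q>1$ is real. We write ${}^gX=gXg^{-1}$ and $X^g=g^{-1}Xg$. Coefficients are in $\overline{\mathbb Q}_\ell$, with $\ell\ne p$.

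A *parabolic subgroup* is a closed subgroup $P$ such that $P^\circ$ is parabolic in $G^\circ$. A *Levi complement* $L$ of $P$ is the normalizer in $P$ of a Levi complement of $P^\circ$. Then $P=U\rtimes L$, where $U$ is the unipotent radical. If $F(L)=L$, then $(g,l)\in G^F\times L^F$ acts by $y\mapsto gyl^{-1}$ on
$$Y_U^G=\{y\in G: y^{-1}F(y)\in U\}.$$
Write $\Lambda(a,X)=\sum_i(-1)^i\operatorname{tr}(a,H^i_c(X))$. Lusztig induction and restriction of class functions are
$$R^G_{L\subset P}f(g)=\frac1{|L^F|}\sum_{l\in L^F}\Lambda((g,l),Y^G_U)f(l),\qquad
{}^*R^G_{L\subset P}f(l)=\frac1{|G^F|}\sum_{g\in G^F}\Lambda((g,l),Y^G_U)f(g).$$
Let $Q=V\rtimes M$ be a second parabolic subgroup, with $F(M)=M$. Let $\mathcal S$ be the set of $x\in G$ such that $L\cap{}^xM$ contains a maximal torus of $G^\circ$. The *Mackey formula* is
$${}^*R^G_{L\subset P}\circ R^G_{M\subset Q}=\sum_{g\in L^F\backslash\mathcal S^F/M^F}R^L_{L\cap{}^gM\subset L\cap{}^gQ}\circ{}^*R^{{}^gM}_{L\cap{}^gM\subset P\cap{}^gM}\circ\operatorname{ad}g.\tag{M}$$

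### 1.2. Previous results

For connected $G$ and a Frobenius map $F$, formula (M) was proved:

- by Deligne when $P$ and $Q$ are $F$-stable [LS];
- by Deligne and Lusztig when $L$ or $M$ is a torus [DL83];
- by Bonnafé for large $q$ [Bo98];
- by Bonnafé and Michel when $q>2$ or $G$ has no component of type ${}^2E_6$, $E_7$ or $E_8$ [BM];
- by Taylor when $Z(G)$ is connected and $G$ has no component of type $E_8$ [Ta];
- in general by Cotner [Co], using the theorem of Gaitsgory, Rozenblyum and Varshavsky that $R^G_{L\subset P}$ is independent of $P$ [GRV, Theorem 8.7.2].

For disconnected $G$, Digne and Michel treated $F$-stable parabolic subgroups and tori [DM94, DM15]. Cía [Ci] proved (M) assuming that $p\nmid|G/G^\circ|$, that certain subgroups of $G/G^\circ$ are normal, and that the hypotheses of [BM] hold.

For connected $G$, formula (M) computes the multiplicity of a Lusztig-induced character in the symmetric space $(G\times G)/G$. For a general symmetric space, Lusztig computed this multiplicity for characters induced from a maximal torus [L90b, Theorem 3.3]. I know of no earlier formula for arbitrary $F$-stable Levi subgroups.

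### 1.3. New results

**Theorem A.** *Formula (M) holds for every reductive group $G$, connected or not, and every Steinberg endomorphism $F$. Consequently $R^G_{L\subset P}$ does not depend on $P$.*

The essential new case is that in which $p$ divides $|G/G^\circ|$. Examples are $O_{2n}$, $GL_n.2$ and $E_6.2$ in characteristic 2, and triality in characteristic 3. Unipotent elements then occur outside $G^\circ$, so passing to centralizers does not reduce the problem to connected groups. Our proof needs only basic Deligne–Lusztig theory. It therefore also gives short proofs of the results of [Co] and [GRV] quoted above.

For the second theorem, let $p$ be odd, $G$ connected and $F$ a Frobenius map. Let $\theta$ be an automorphism of $G$ with $\theta^2=1$ and $\theta F=F\theta$. Let $K$ be an $F$-stable group with $(G^\theta)^\circ\subset K\subset G^\theta$.

For a Levi subgroup $L$, put $L^\flat=L\cap\theta(L)$. Call $L$ *adapted* if $L^\flat$ contains a maximal torus of $G$. In that case $L^\flat$ is a Levi subgroup containing $K\cap L$. Suppose that $L$ is adapted and $F$-stable, and let $U^-$ be the unipotent radical opposite to $U$. Put
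$$\mathfrak e=\operatorname{Lie}(U\cap F(U^-)),\qquad \mathfrak e^-=\operatorname{Lie}(U^-\cap F(U)),\qquad E=\mathfrak e\cap\theta(\mathfrak e^-),$$
$$\eta_L(k)=\eta^G_L(k)=\det(-\operatorname{Ad}k\mid E)\qquad(k\in G^\theta\cap L).$$
By Lemma 4.1, $\eta_L(k)=\pm1$, and for $F$-fixed $k$ this sign does not depend on $P$. We regard it as an integer.

**Theorem B.** *Let $L$ be any $F$-stable Levi subgroup of $G$, and $f$ any class function on $L^F$. Let $\phi$ be a class function on $K^F$ whose value at each element depends only on its semisimple part, for example $\phi=1$. Then*
$$\big\langle R_L^Gf,\ \phi\big\rangle_{K^F}=\sum_{\substack{g\in K^F\backslash G^F/L^F\\ {}^gL\text{ adapted}}}\Big\langle{}^*R^{{}^gL}_{({}^gL)^\flat}({}^gf),\ \eta_{{}^gL}\,\phi\Big\rangle_{(K\cap{}^gL)^F}.$$

There is no condition on $q$ other than being odd. Taking $\phi=1$ gives the following special cases.

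- If $G=H\times H$ and $\theta$ exchanges the factors, then $E$ is a sum of two dual modules. Hence $\eta=1$, and we recover (M) for $H$.
- If $L$ is a torus, we recover Lusztig's formula.
- If $\pm R_L^Gf$ is irreducible, the theorem expresses the dimension of its $K^F$-invariants through symmetric spaces of Levi subgroups.

**Sources of ideas.** Descent to centralizers comes from [DL76, proof of 6.8], and twisting by linear characters from [Bo98]. The use of a field extension of large prime degree is due to Cotner [Co], following Digne [Di]. The stalk studied in Lemma 5.2 is related to [L84, 9.5] and [Bo04].

## 2. Preliminaries

### 2.1. Lefschetz numbers

Let $a$ be an automorphism of finite order of a quasi-projective variety $X$. We use the standard properties of $\Lambda(a,X)$ from [DL76, §3] and [DM20]. It is an integer, it is additive in $X$, and it is unchanged by equivariant fibrations in affine spaces. If $s$ and $u$ are the $p'$-part and the $p$-part of $a$, then
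$$\Lambda(a,X)=\Lambda(u,X^s).\tag{2.1}$$
Suppose that $\sigma$ commutes with $a$ and $\sigma^r=1$, where $r\neq p$ is a prime not dividing the order of $a$. Then (2.1) gives
$$\Lambda(a,X^\sigma)=\Lambda(a\sigma,X)\equiv\Lambda(a,X)\pmod r.\tag{2.2}$$

### 2.2. Cocharacters

Choose a cocharacter $\lambda$ with $L^\circ=C_{G^\circ}(\lambda)$ and $U=\{g:\lim_{t\to0}{}^{\lambda(t)}g=1\}$. After summing its $L/L^\circ$-conjugates, we may assume that $L$ centralizes $\lambda$. Conversely, every group between $C_{G^\circ}(\lambda)$ and $C_G(\lambda)$ is a Levi complement of a parabolic subgroup with radical $U$.

Choose $\mu$ in the same way for $(M,Q)$. Then
$$x\in\mathcal S\iff\lambda\text{ and }{}^x\mu\text{ commute}.\tag{2.3}$$
In that case ${}^x\mu$ defines the parabolic subgroup $(L\cap{}^xV)\rtimes(L\cap{}^xM)$ of $L$.

If $s\in L$ is semisimple, then $C_G(s)$ is reductive, and $\lambda$ defines its parabolic subgroup $C_U(s)\rtimes C_L(s)$. For every $l\in L$ the group $C_U(l)$ is connected, because $\lambda$ contracts it.

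### 2.3. Geometric conjugacy

Let $G$ be connected. Each $\alpha\in\operatorname{Irr}G^F$ occurs in some $R_T^G\vartheta$. All pairs $(T,\vartheta)$ such that $\alpha\otimes\bar\vartheta$ occurs in some cohomology group of a Deligne–Lusztig variety for $T$ lie in one geometric conjugacy class $[\alpha]$ [DL76, 6.2, 7.7 and §11].

For a Borel subgroup $TU'$ of $L$ we have $Y^G_U\times_{L^F}Y^L_{U'}\cong Y^G_{UU'}$. The Künneth formula therefore gives
$$\text{if $\alpha\otimes\bar\beta$ occurs in some $H^i_c(Y^G_U)$, then }[\beta]\subset[\alpha].\tag{2.4}$$

### 2.4. Cyclic products

Call $(G,F)$ *$r$-cyclic* if $G=G_1\times\dots\times G_r$ and $F(G_i)=G_{i+1}$, with indices modulo $r$. For any $(G,F)$, the pair
$$\tilde G=G\times\dots\times G,\qquad\tilde F(g_1,\dots,g_r)=(Fg_r,Fg_1,\dots,Fg_{r-1})$$
is $r$-cyclic, with the same $q$. The cyclic shift $\sigma$ commutes with $\tilde F$. Its fixed group is the diagonal copy of $(G,F)$.

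## 3. Proof of Theorem A

Consider the varieties
$$X=\{(x,a,b)\in G\times U\times V: aF(x)=xb\},$$
$$X'=\{(x,a,b): x\in\mathcal S,\ a\in L\cap{}^xV,\ b\in M\cap U^x,\ F(x)=axb^{-1}\}.$$
On both, $(l,m)\in L^F\times M^F$ acts by $(x,a,b)\mapsto(lxm^{-1},{}^la,{}^mb)$. We say that an operator has *kernel* $\kappa$ if it sends $f$ to $|M^F|^{-1}\sum_m\kappa(\cdot,m)f(m)$.

**Lemma 3.1.** *The left and right sides of (M) have kernels $\Lambda((l,m),X)$ and $\Lambda((l,m),X')$ respectively.*

*Proof.* The kernel of the left side is the Lefschetz number of $G^F\backslash(Y^G_U\times Y^G_V)$. By Lang's theorem, the map
$$(y,z)\mapsto(y^{-1}z,\ y^{-1}F(y),\ z^{-1}F(z))$$
identifies this quotient with $X$.

The term indexed by $g$ on the right corresponds to $(Y^L_{L\cap{}^gV}\times Y^M_{M\cap U^g})/(L\cap{}^gM)^F$. The disjoint union of these varieties is the quotient of
$$\{(y,g,z)\in L\times\mathcal S^F\times M: y^{-1}F(y)\in{}^gV,\ z^{-1}F(z)\in U^g\}$$
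by the action $(y,g,z)\mapsto(yl^{-1},lgm^{-1},zm^{-1})$ of $L^F\times M^F$. The map
$$(y,g,z)\mapsto(ygz^{-1},\ F(y)y^{-1},\ F(z)z^{-1})$$
identifies this quotient with $X'$. Indeed, given $(x,a,b)\in X'$, Lang's theorem provides $y\in L$ and $z\in M$ with $F(y)y^{-1}=a$ and $F(z)z^{-1}=b$. They are unique up to $L^F$ and $M^F$, and $g=y^{-1}xz$ lies in $\mathcal S^F$. ∎

Let $X_0$ and $X'_0$ be the parts of $X$ and $X'$ where $x\in G^\circ$. They are the varieties attached to $(G^\circ,L^\circ,M^\circ)$. For $(l,m)\in L^F\times M^F$ with $lG^\circ=mG^\circ$, put
$$\delta(l,m)=\Lambda((l,m),X_0)-\Lambda((l,m),X'_0).$$

**Lemma 3.2.** *Let $l=su\in L^F$ and $m=tv\in M^F$ be Jordan decompositions. Then $\Lambda((l,m),X)-\Lambda((l,m),X')$ is a sum of numbers $\delta(u,{}^gv)$ attached to triples $(C_G(s),C_L(s),C_{{}^gM}(s))$, where $g\in G^F$ and ${}^gt=s$. The same is true of $\delta(l,m)$ when it is defined.*

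*Proof.* By (2.1), we may pass to the fixed points of $(s,t)$ and let $(u,v)$ act. On these fixed points, $x$ lies in $\{x:{}^xt=s\}$, which is a finite union of cosets $C^\circ_G(s)g$.

In both varieties, $a$ and $b$ then lie in connected unipotent subgroups of $C_G(s)$ and $C_G(t)$. Hence $F(x)\in C^\circ_G(s)x$. So only $F$-stable cosets occur, and we may take $g\in G^F$. Only the cosets stable under $(u,v)$ contribute to the trace.

On such a coset, substitute $(xg^{-1},a,{}^gb)$ for $(x,a,b)$. By §2.2, and in particular (2.3), this identifies the two pieces with the varieties $X_0$ and $X_0'$ of the stated triple. ∎

**Proposition 3.3.** *Fix $q>1$ and $N$. There is an $r_0$ such that $\delta=0$ whenever $(G,F)$ is $r$-cyclic with parameter $q$, $r\ge r_0$ and $\dim G_1\le N$.*

*Proof.* Let $c$ be an upper bound for $|W(H)|\cdot|Z(H)/Z(H)^\circ|$ over connected reductive groups $H$ of dimension at most $N$, where $W(H)$ is the Weyl group. Choose $r_0$ with $q^{r_0}-1>c$.

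We use induction on $\dim G$. The centralizer of a semisimple element of $G^F$ again satisfies the hypotheses. By Lemma 3.2, it therefore suffices to prove $\delta(u,v)=0$ for unipotent $u$ and $v$. We may replace $L$ and $M$ by $L^\circ\langle u\rangle$ and $M^\circ\langle v\rangle$.

If $U=1$, then $(x,1,b)\mapsto(x,{}^xb,1)$ is an equivariant isomorphism $X_0\to X_0'$. So assume $U\ne1$.

*The support of $\delta$.* The function $\delta$ is a virtual character of $\Gamma=\Gamma_0\langle(u,v)\rangle$, where $\Gamma_0=L^{\circ F}\times M^{\circ F}$. All semisimple elements of $\Gamma$ lie in $\Gamma_0$. By Lemma 3.2 and induction, $\delta(l,m)=0$ unless the semisimple part of $l$ lies in $Z(G^\circ)^F$.

*Many linear characters fix $\delta$.* Let $B=[L,L^\circ]\,Z(G^\circ)^\circ$, a connected $F$-stable normal subgroup of $L$, and let $D=L^\circ/B$. The torus $D$ is nontrivial, because $\det(\operatorname{Ad}\mid\operatorname{Lie}U)$ is a nontrivial character of it. It is a product of $r$ tori $D_i$ permuted cyclically by $F$. Hence $|D^F|=|D_1^{F^r}|\ge q^r-1$.

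Let $\Xi$ be the group of characters of $D^F$ that are trivial on the image of $Z(G^\circ)^F$. That image has order at most $|Z(G_1^\circ)/Z(G_1^\circ)^\circ|$. Therefore
$$|\Xi|>|W(G_1^\circ)|.\tag{3.1}$$
The group $L^F/B^F$ is a central extension of a cyclic $p$-group by the $p'$-group $D^F$, so it is their direct product. Thus each $\xi\in\Xi$ defines a linear character of $L^F$, and hence of $\Gamma$, that is trivial on unipotent elements. The support property gives $\xi\delta=\delta$.

*A contradiction.* Suppose $\delta\neq0$ on $\Gamma$. Choose an irreducible constituent of $\delta$, and an irreducible constituent $\alpha\otimes\bar\beta$ of its restriction to $\Gamma_0$. For every $\xi\in\Xi$, the character $\alpha\xi\otimes\bar\beta$ occurs in a cohomology group of $X_0$ or $X'_0$. Apply (2.4) to the descriptions of these varieties in Lemma 3.1. In either case, $[\alpha\xi]$ and $[\beta]$ lie in the same geometric conjugacy class of $G^\circ$.

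Choose $(T,\vartheta)$ such that $\alpha$ occurs in $R_T^{L^\circ}\vartheta$. Then $\alpha\xi$ occurs in $R_T^{L^\circ}(\vartheta\xi)$. So the pairs $(T,\vartheta\xi)$ are all geometrically conjugate in $G^\circ$. They are distinct, because $T\cap B$ is connected and hence $T^F\to D^F$ is onto.

For sufficiently divisible $n$, let $\mathrm N:T^{F^n}\to T^F$ be the norm. For each $\xi$ there is a $w\in\prod_iW(G_i^\circ)$ with $(\vartheta\xi)\circ\mathrm N={}^w(\vartheta\circ\mathrm N)$. The norm already maps $(T\cap G_1)^{F^n}$ onto $T^F$. So $\xi$ is determined by the first component of $w$. This contradicts (3.1). ∎

*Proof of Theorem A.* By Lemmas 3.1 and 3.2, it suffices to show that $\delta(u,v)=0$ for unipotent $u,v$ and arbitrary $(G,F)$.

For a prime $r\ne p$, form $(\tilde G,\tilde F)$ as in §2.4, with the $r$-fold products of $L,U,M,V$. The shift $\sigma$ acts on the resulting varieties $\tilde X_0$ and $\tilde X'_0$, and commutes with the diagonal element $(u,v)$. Its fixed varieties are $X_0$ and $X'_0$. By (2.2) and Proposition 3.3,
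$$\delta(u,v)\equiv\tilde\delta(u,v)=0\pmod r$$
for every large prime $r$. Hence $\delta(u,v)=0$, which proves (M).

Independence of $P$ follows by the usual induction on $\dim G$. It is trivial if $L^\circ=G^\circ$. Otherwise, (M) and the induction hypothesis show that $\langle R^G_{L\subset P}f,R^G_{L\subset P'}f\rangle$ depends on neither $P$ nor $P'$. For a character $f$, the difference $R^G_{L\subset P}f-R^G_{L\subset P'}f$ therefore has norm zero. ∎

## 4. Reductions for Theorem B

From now on we are in the setting of Theorem B. We use these standard facts about involutions in odd characteristic [St, Spr].

- The group $G^\theta$ is reductive, and its unipotent elements lie in $(G^\theta)^\circ$.
- The centralizer in $G$ of a maximal torus of $(G^\theta)^\circ$ is a maximal torus. Hence $G$ has a maximal torus stable under $F$ and $\theta$.
- Every parabolic subgroup $P$ contains a $\theta$-stable maximal torus, and $(G^\theta)^\circ$ has finitely many orbits on $G/P$.

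We also use that the fixed locus of a torus or a finite $p'$-group on a smooth variety is smooth, with tangent space the space of fixed vectors. Jordan decompositions are written $g=g_sg_u$. For semisimple $s$, write $G_s=C_G^\circ(s)$. If $s\in L$, then $L_s=L\cap G_s$.

**Lemma 4.1.** *Let $L$ be adapted and $F$-stable.*

(a) *For $k=su\in G^\theta\cap L$ we have $\eta_L^G(k)=(-1)^{\dim E^s}$. If $F(k)=k$, this equals $\eta^{G_s}_{L_s}(1)$.*

(b) *For $F(k)=k$, the sign $\eta^G_L(k)$ is independent of $P$.*

(c) *If $L'\subset L$ is adapted and $F$-stable, then $\eta^G_{L'}(1)=\eta^G_L(1)\,\eta^{L^\flat}_{L'\cap L^\flat}(1)$.*

*Proof.* (a) For a maximal torus of $L^\flat$ containing $s$, the roots in $\theta(E)$ are the negatives of those in $E$. Since $\theta(s)=s$, the multiset of eigenvalues of $s$ on $E$ is stable under inversion. This gives the first formula. Finally, $E^s$ is the space $E$ attached to $L_s\subset G_s$.

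(b) By (a), we may take $k=1$. Choose a maximal torus of $L^\flat$ stable under $F$ and $\theta$. Call a root $\alpha$ *real* if $\theta\alpha=-\alpha$. The involution $-\theta$ permutes the roots in $E$. So $\dim E$ has the parity of the number of real roots in $\mathfrak e$.

Consider an $F$-orbit $\omega$ of real roots outside $L$. Its roots in $\mathfrak e$ count the passages from $U^-$ to $U$ as one goes round $\omega$. This number is the same for $\omega$ and $-\omega$, and it is odd if $\omega=-\omega$. Thus
$$\eta^G_L(1)=(-1)^{n(G)-n(L)},$$
where $n(H)$ is the number of $F$-orbits $\omega=-\omega$ of real roots of $H$. This proves (b).

(c) Take the torus inside $(L')^\flat$, and use $n(L)=n(L^\flat)$ and $n(L')=n(L'\cap L^\flat)$. ∎

For adapted $L$, put
$$J^G(L,f)=\sum_{k\in(K\cap L)^F}\eta_L(k)\,{}^*R^L_{L^\flat}f(k).$$
Put $J^G(L,f)=0$ if $L$ is not adapted. Consider the difference
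$$\sum_{k\in K^F}R^G_Lf(k)-\sum_{g\in G^F/L^F}J^G({}^gL,{}^gf).\tag{4.1}$$
For semisimple $s\in K^F$, let $\Delta^G_s(L,f)$ be the part of (4.1) in which every sum over $k$ is restricted to $k_s=s$. It does not depend on the choice of $K$ containing $s$.

The difference of the two sides in Theorem B is $|K^F|^{-1}\sum_s\phi(s^{-1})\Delta_s^G(L,f)$. We shall prove that every $\Delta_s^G(L,f)$ is zero.

Let $d_sf$ be the function on $L_s^F$ equal to $f(su)$ at unipotent $u$, and zero elsewhere.

**Lemma 4.2.** *We have*
$$\Delta_s^G(L,f)=\sum_h\Delta_1^{G_s}\big(({}^hL)_s,\ d_s({}^hf)\big),$$
*where $h$ runs over $G_s^F\backslash\{h\in G^F:s\in{}^hL\}/L^F$.*

*Proof.* The character formulas [DM20] are
$$d_sR_L^Gf=\sum_hR^{G_s}_{({}^hL)_s}d_s({}^hf),\qquad d_s\circ{}^*R^L_{L^\flat}={}^*R^{L_s}_{(L^\flat)_s}\circ d_s.$$
The elements of $K^F$ with semisimple part $s$ are the $su$ with $u\in(G_s^\theta)^F$ unipotent. The cosets $gL^F$ with $s\in{}^gL$ are the $g'hL^F$ with $g'\in G_s^F/({}^hL)_s^F$.

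By (2.3), a Levi subgroup $L$ containing $s$ is adapted in $G$ exactly when $L_s$ is adapted in $G_s$. In that case $(L^\flat)_s=(L_s)^\flat$. The signs agree by Lemma 4.1(a), so the two sides agree term by term. ∎

**Lemma 4.3.** *Assume that $\Delta_1=0$ in all groups of dimension less than $\dim G$. Let $L'\subset L\subsetneq G$ be $F$-stable Levi subgroups, and let $\gamma$ be a unipotently supported class function on $L'^F$. Then $\Delta_1^G(L,R^L_{L'}\gamma)=\Delta_1^G(L',\gamma)$.*

*Proof.* By transitivity of induction, it suffices to prove the following identity for $L$ and its $G^F$-conjugates:
$$J^G(L,R^L_{L'}\gamma)=\sum_{l\in L^F/L'^F}J^G({}^lL',{}^l\gamma).$$
Both sides vanish if $L$ is not adapted. Otherwise put $M=L^\flat$. Expand ${}^*R^L_MR^L_{L'}\gamma$ by Theorem A, and apply $\Delta_1^M=0$ to each term. The left side becomes
$$\eta_L^G(1)\sum_lJ^M\big(M\cap{}^lL',\ {}^*R^{{}^lL'}_{M\cap{}^lL'}({}^l\gamma)\big),$$
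summed over those $l\in L^F/L'^F$ for which $M\cap{}^lL'$ contains a maximal torus.

Now $(M\cap{}^lL')^\flat=({}^lL')^\flat$. The identity follows from transitivity of restriction and Lemma 4.1(c). ∎

**Lemma 4.4.** *If $\Delta_1^G(L,\cdot)$ vanishes for $F^r$ for all large primes $r$, then it vanishes for $F$.*

*Proof.* By Dirichlet's theorem, there are infinitely many primes $r\nmid p|G^F|$ with $F^r(U)=F(U)$. Fix one. The action of $F$ on $G^{F^r}$ has order dividing $r$, so $r\nmid|G^{F^r}|$. We repeatedly use that an $F$-invariant sum with terms in $\mathbb Z_{(r)}$ is congruent modulo $r$ to the sum over the $F$-fixed indices.

Let $\Lambda_n(g,l)$ be the kernel of $R_L^G$ for $F^n$. By Theorem A it is independent of $U$, so $\Lambda_r(Fg,Fl)=\Lambda_r(g,l)$. We claim that
$$\Lambda_r(g,l)\equiv\Lambda_1(g,l)\pmod r\qquad(g\in G^F,\ l\in L^F).\tag{4.2}$$
In $(\tilde G,\tilde F)$, consider the two unipotent radicals
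$$U\times\dots\times U\qquad\text{and}\qquad F^r(U)\times F(U)\times\dots\times F^{r-1}(U).$$
By Theorem A, their varieties have the same Lefschetz number at the diagonal element $(g,l)$. For the first variety, this number is congruent to $\Lambda_1(g,l)$ by (2.2). For the second, projection to the first factor is a fibration in affine spaces over $\{y:y^{-1}F^r(y)\in F^r(U)\}$, so the number is $\Lambda_r(g,l)$. This proves (4.2).

Say that a class function $f'$ on $L^{F^r}$ *lifts* a class function $f$ on $L^F$ if both take values in $\mathbb Z_{(r)}$, $f'\circ F=f'$, and $f'\equiv f$ on $L^F$. By (4.2), induction and restriction between $F$-stable Levi subgroups take lifts to lifts.

Let $f'$ lift $f$, and consider $\Delta_1^G(L,f')$ for $F^r$. Its terms indexed by $gL\in(G/L)^{F^r}$ are invariant under $g\mapsto F(g)$. For $g\in G^F$, the signs for $F$ and $F^r$ agree, because $F^r(U)=F(U)$. Hence $\Delta_1^G(L,f')\equiv\Delta_1^G(L,f)\pmod r$.

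The functions $f(x)=\#\{l\in L^F:{}^lv=x\}$, for $v\in L^F$, span the class functions. Each is lifted by the same count in $L^{F^r}$. So the rational number $\Delta_1^G(L,f)$ is divisible by infinitely many primes, and is zero. ∎

## 5. Generic cuspidal functions

In this section $G$ is semisimple, $K=(G^\theta)^\circ$ and $S=Z(L)^\circ$. We identify orbits with the corresponding homogeneous spaces. The comparison maps are finite bijections, so they do not affect cohomology.

### 5.1. Results of Lusztig

Let $(C,\mathcal E)$ be an $F$-stable cuspidal pair for $L$ in the sense of [L84], with $C$ a unipotent class. Let $\gamma$ be its characteristic function. Let $\chi$ be a character of $S^F$, with Kummer local system $\mathcal L_\chi$.

On $\Sigma=SC$, the local system $\mathcal F=\mathcal L_\chi\boxtimes\mathcal E$ has characteristic function $f(zv)=\chi(z)\gamma(v)$. We extend $f$ by zero to $L^F$. The system $\mathcal F$ induces $G$-equivariant local systems, also written $\mathcal F$, on
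$$\mathcal Q=\{(g,xL):x^{-1}gx\in\Sigma\},\qquad\mathcal P=\{(g,xP):x^{-1}gx\in\Sigma U\}.$$
They are compatible with the map $\mathcal Q\to\mathcal P$. Frobenius acts on $(\mathcal Q,\mathcal F)$, but in general not on $\mathcal P$. Let $\psi:\mathcal P\to G$ be the projection, and let $\mathcal K=R\psi_!\mathcal F$.

We use the following results. They hold in every characteristic by [L12]; see [L21, 0.1, 1.9 and 3.3].

**(C1)** For $v\in C$, the group $C_L^\circ(v)/S$ is unipotent. The intersection complex of $\mathcal E$ is its extension by zero. If $V$ is the unipotent radical of a proper parabolic subgroup of $L$ containing $y$, then $H^*_c(C\cap yV,\mathcal E)=0$. See [L84, 2.8], [L85, 6.9, 7.1, 23.1] and [L12].

**(C2)** Let $Y$ be the set of conjugates of elements $zv\in\Sigma$ with $G_z=L$. Over $Y$, the map $\mathcal Q\to\mathcal P$ is an isomorphism and $\psi$ is a finite covering. The complex $\mathcal K$ is the intersection complex of $\mathcal K|_Y$. It therefore inherits a $G$-equivariant Frobenius structure from $\mathcal Q|_Y$. See [L84, 3.2, 4.3, 4.5] and [L85, 8.2].

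**(C3)** If $q$ exceeds a bound depending only on the root datum, the characteristic function of $\mathcal K$ is $R_L^Gf$ [L90a, 1.14, 9.2].

**(C4)** For such $q$, the unipotently supported class functions on $L^F$ are spanned by the $R^L_{L'}\gamma'$, where $\gamma'$ is the characteristic function of an $F$-stable unipotent cuspidal pair of an $F$-stable Levi subgroup $L'$. Those with $L'\neq L$ are orthogonal to those with $L'=L$. This is (C3) together with [L85, §§9, 24].

By (C4) and transitivity, ${}^*R^L_{L'}\gamma=0$ for $L'\ne L$. Restriction commutes with central translations, so also ${}^*R^L_{L'}f=0$.

The automorphisms of $G$ that stabilize $L$ induce a finite group of automorphisms of $S$. Call $\chi$ *generic* if $\mathcal L_\chi$ is nontrivial on $(S^a)^\circ$ for every $a$ in this group with $(S^a)^\circ\ne1$.

**Proposition 5.1.** *If (C3) and (C4) hold and $\chi$ is generic, then (4.1) vanishes for $f$.*

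We shall compute both terms of (4.1) on
$$Z_0=\{(k,xL)\in\mathcal Q: k\in K,\ \theta\text{ acts on }{}^xS\text{ by inversion}\}.$$

### 5.2. Frobenius on a stalk

Let $\mathcal P_g$ and $\mathcal Q_g$ be the fibres over $g\in G$. Write $G\cdot C$ for the conjugacy class of $G$ containing $C$.

**Lemma 5.2.** *Let $g$ lie in the image of $Z_0\to K$, and put $H=C_G^\circ(g)$.*

(a) *The connected components of $\mathcal Q_g$ and $\mathcal P_g$ are $H$-orbits, and they correspond bijectively. All components $c$ of $\mathcal P_g$ have the same dimension $m$. On each of them $\mathcal F$ is constant, say with value $\mathcal F_c$. Thus*
$$\mathcal H^{2m}(\mathcal K)_g=\bigoplus_c\mathcal F_c(-m).$$

(b) *Suppose $F(g)=g$. On each summand, the Frobenius map of $\mathcal K$ agrees up to sign with the one induced by $(\mathcal Q_g,\mathcal F)$. If $c$ contains $xP$, with $x\in G^F$ and $(g,xL)\in Z_0$, then the sign on $c$ is $\eta_{{}^xL}(g)$.*

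*Proof of (a).* We first show that $\mathcal Q_g\to\mathcal P_g$ is onto. Let $y\in zvU$, with $z\in S$, $v\in C$ and $y_u\in G\cdot C$. It suffices to show that $y$ is $U$-conjugate to $zv$.

The cocharacter $\lambda$ contracts $y_u$ to $v$ in the smooth variety $G/C_G(v)$. The set of points contracted to $v$ is an affine space, whose dimension is that of the positive part of the tangent space [BB, He]. This dimension is $\dim U-\dim C_U(v)$. The $U$-orbit of $v$ is closed, lies in this set and has the same dimension, so it is the whole set.

We may therefore assume $y_u=v$. Then $y_s\in zC_U(v)$. In the connected solvable group $SC_U(v)$, this semisimple element is $C_U(v)$-conjugate to $z$. This proves surjectivity.

Only finitely many elements of $S$ are conjugate to $g_s$, so $H$ has finitely many orbits on $\mathcal Q_g$. For $xL\in\mathcal Q_g$, the torus ${}^xS$ is maximal in $H$ by (C1). The stabilizers of $xL$ and $xP$ in $H$ are the connected groups $C_H({}^xS)$ and $C_H({}^xS)\,C_{{}^xU}(g)$. So $\mathcal F$ is constant on the orbits. The fibre of $\mathcal Q_g\to\mathcal P_g$ through $xL$ is a single orbit of $C_{{}^xU}(g)\subset H$. So the $H$-orbits correspond bijectively.

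By hypothesis, $\theta$ stabilizes $H$ and inverts one of its maximal tori. Hence the nonzero weights of any maximal torus on $\operatorname{Lie}H$ form a multiset stable under negation. Let $2m$ be their number.

The weights of ${}^xS$ on the tangent space of $H\cdot xP$ at $xP$ are the $m$ weights that are negative on ${}^x\lambda$. So all orbits in $\mathcal P_g$ have dimension $m$, and all orbits in $\mathcal Q_g$ have dimension $2m$. The orbits are therefore closed, and they are the components.

*Proof of (b).* We use torus localization to carry the description of Frobenius in (C2) from $Y$ to the point $g$.

Choose an $F$-stable maximal torus $T$ of $H$, and put $\Omega=\{xL\in\mathcal Q_g:{}^xS=T\}$. This finite $F$-stable set meets every component. By conjugacy of maximal tori in the stabilizers, it maps bijectively onto the $T$-fixed points of $\mathcal P_g$.

The torus $T$ acts trivially by conjugation on the coset $Tg$, and $Tg\times\Omega$ is an $F$-stable subvariety of $\mathcal Q$. Restriction to its image in $\mathcal P$ gives a morphism of $T$-equivariant complexes on $Tg$:
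$$\mathcal K|_{Tg}\longrightarrow\mathcal G:=\bigoplus_{\omega\in\Omega}\mathcal F|_{Tg\times\{\omega\}}.$$
Take the direct image of degree $2m$ along $Tg\times BT\to Tg$. This gives a map from a constructible sheaf to the local system $\mathcal G\otimes H^{2m}(BT)$.

By (C2), this map commutes with Frobenius on a dense open subset of $Tg$. A local system on $Tg$ has no nonzero subsheaf supported on a proper closed subset. So the map commutes with Frobenius everywhere. Its stalk at $g$ is the restriction map in compactly supported equivariant cohomology,
$$H^{2m}_{c,T}(\mathcal P_g,\mathcal F)\longrightarrow\bigoplus_{\omega\in\Omega}\mathcal F_\omega\otimes H^{2m}(BT),\qquad b\mapsto(b_\omega).\tag{5.1}$$

Let $e_\omega$ be the product of the tangent weights at the fixed point $\omega$. By the localization formula, the image of $b$ in $H_c^{2m}(\mathcal P_g,\mathcal F)$ has $c$-component $\sum_{\omega\in c}b_\omega/e_\omega$.

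Each $e_\omega$ is a product of one weight from each opposite pair of nonzero weights on $\operatorname{Lie}H$. The map $q^{-1}F^*$ permutes these weights. Hence $F^*e_{F\omega}=\epsilon_\omega q^me_\omega$, with $\epsilon_\omega=\pm1$.

For $a\in\mathcal F_{F\omega}$, let $b$ be its Gysin class at $F\omega$. It restricts to $ae_{F\omega}$ at $F\omega$ and to zero elsewhere, and its image in $H_c^{2m}$ is $a$. Let $\varphi$ be the Frobenius map of $\mathcal F$. Since (5.1) commutes with Frobenius, the Frobenius transform of $b$ restricts to $\epsilon_\omega q^m\varphi(a)e_\omega$ at $\omega$ and to zero elsewhere. So Frobenius sends $a$ to $\epsilon_\omega q^m\varphi(a)$. This proves the first assertion.

For the second, conjugate $L$ so that $x=1$, and take $T=S$ and $\omega=L$. Write $g=zv$. Counting the factors of $e_\omega$ that change sign gives
$$\epsilon_\omega=(-1)^{\dim(\mathfrak e\cap\operatorname{Lie}H)}.$$
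Since $\theta$ inverts $S$, we have $E=\mathfrak e$, and so $\eta_L(g)=(-1)^{\dim(\mathfrak e\cap\operatorname{Lie}G_z)}$.

Whether an $S$-weight space lies in $\mathfrak e$ depends only on the ray $\rho$ spanned by its weight. Let $a_\rho$ and $b_\rho$ be the total multiplicities of weights on $\rho$ in $\operatorname{Lie}G_z$ and $\operatorname{Lie}H$. It remains to show that $a_\rho\equiv b_\rho\pmod2$.

Let $G_\rho$ be the centralizer in $G_z$ of the codimension-one subtorus of $S$ killed by $\rho$. It is reductive and $\theta$-stable, and $\theta$ exchanges its weight spaces on $\rho$ and $-\rho$. Therefore
$$\dim G_\rho^\theta=\dim L^\theta+a_\rho,\qquad\dim C_{G_\rho}(v)^\theta=\dim C_L(v)^\theta+b_\rho.$$
So $a_\rho-b_\rho$ is the difference of the dimensions of the classes of $v$ in $(G_\rho^\theta)^\circ$ and $(L^\theta)^\circ$. Unipotent classes of a connected reductive group have even dimension in every characteristic [Spa, II.10.15]. This finishes the proof. ∎

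### 5.3. Proof of Proposition 5.1

We show that both terms of (4.1) equal
$$\sum_{(k,xL)\in Z_0^F}\eta_{{}^xL}(k)\,f(x^{-1}kx),\tag{5.2}$$
where the representatives $x$ are taken in $G^F$.

*Step 1: the second term.* If ${}^xL$ is not $\theta$-stable, then $J^G({}^xL,{}^xf)=0$, because all proper restrictions of $f$ vanish.

Suppose ${}^xL$ is $\theta$-stable and $S^+=(({}^xS)^\theta)^\circ$ is nontrivial. The sign $\eta_{{}^xL}$ is invariant under translation by the connected group $S^+$, while ${}^x\chi$ is nontrivial on $(S^+)^F$ by genericity. So again $J^G({}^xL,{}^xf)=0$. The remaining terms give (5.2).

*Step 2: vanishing outside $Z_0$.* By (C3) and the trace formula for quotient stacks [Su], the first term of (4.1) is $|K^F|$ times the trace of Frobenius on
$$\mathbb H=H_c^*([K/K],\mathcal K)=H^*_c([Z/K],\mathcal F),\qquad Z=\psi^{-1}(K).$$
Stratify $Z$ by the $K$-orbits on $G/P$. Rationality plays no role in this step. To study one stratum, we may therefore conjugate the data so that the orbit is that of $P$, and $L$ contains a $\theta$-stable maximal torus. The stratum of $[Z/K]$ is then $[(K\cap\Sigma U)/(K\cap P)]$.

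Put $V=L\cap\theta(U)$. We have $P\cap\theta(P)=R\rtimes L^\flat$, where $R$ is connected unipotent and $R/(U\cap\theta(U))\cong V\times\theta(V)$. Since $p$ is odd, $R^\theta$ is connected and maps onto $V$ with connected kernel. So the projection $P\to L$ maps $K\cap P$ onto $(K\cap L^\flat)V$ with connected unipotent kernel. The stratum therefore has zero cohomology if
$$H_c^*\big(\Sigma\cap(K\cap L^\flat)V,\ \mathcal F\big)=0.$$

If $L^\flat\neq L$, this holds by (C1), applied to the fibres over $K\cap L^\flat$. If $L^\flat=L$, the variety is $(K\cap S)\times(K\cap C)$. By genericity, its cohomology then vanishes unless $\theta$ inverts $S$.

If $\theta$ inverts $S$, then $\theta(P)$ is opposite to $P$ and $P\cap\theta(P)=L$. The orbit of $P$ is then open, and $K\cap\Sigma U=K\cap\Sigma$. So the remaining strata form an open subset of $Z$, which we identify with $Z_0$. We obtain an isomorphism
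$$H_c^*([Z_0/K],\mathcal F)\xrightarrow{\ \sim\ }\mathbb H.\tag{5.3}$$
It need not commute with Frobenius. The next two steps find the discrepancy.

*Step 3: an injective restriction map.* Put
$$D=\{k\in K:k_s^2=1,\ k_u\in G\cdot C\}.$$
This set contains the image of $Z_0$, because for $(k,xL)\in Z_0$ the element $k_s$ is both fixed and inverted by $\theta$.

On the closure $\overline D$, both Jordan components are fixed powers of $k$. So for $k\in\overline D\setminus D$, the element $k_u$ lies in the boundary of $G\cdot C$. On the other hand, if $\mathcal P_k\neq\emptyset$, then the closure of the class of $k_u$ contains $C$. Hence $\mathcal K$ vanishes on $\overline D\setminus D$, and restriction gives a Frobenius-equivariant map
$$\operatorname{res}:\mathbb H\to H_c^*([D/K],\mathcal K).$$

The $K$-orbits in $D$ are open. Indeed, the elements $z\in K$ with $z^2=1$ form finitely many closed classes. For fixed $z$, the $2$-group $B=\langle\theta,\operatorname{Int}z\rangle$ acts on $G\cdot C$. At a fixed point $v$, the tangent space of $(G/C_G(v))^B$ is the image of $\operatorname{Lie}G^B$. So the orbit of $v$ under $(G^B)^\circ\subset C_K(z)$ is open in the fixed locus.

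The target of $\operatorname{res}$ is therefore the direct sum of the spaces $H_c^*([\mathcal P_g/C_K(g)],\mathcal F)$, where $g$ runs over the classes in $D$.

Let $\mathcal Z$ be the $K$-orbit of a point $(g,xL)\in Z_0$. Let $A=C_K(g)\cap{}^xL$ be its stabilizer, and let $c$ be the component of $\mathcal P_g$ containing $xP$. The involution $\theta$ exchanges the positive and negative weight spaces of ${}^x\lambda$ in $\operatorname{Lie}C_G(g)$. So the $C_K^\circ(g)$-orbit of $xP$ is open in $c$. Thus $[\mathcal Z/K]=BA$ is open and dense in a connected component of $[\mathcal P_g/C_K(g)]$. In particular, $Z_0$ is a finite union of open $K$-orbits.

By (C1), $A^\circ$ is unipotent, since $\theta$ inverts ${}^xS$. Hence $H^*_c(BA,\mathcal F)$ is concentrated in top degree. It maps isomorphically onto the top cohomology of the component containing $BA$. Together with (5.3), this shows that $\operatorname{res}$ is injective. Its image is the direct sum of these top cohomology groups, one for each orbit $\mathcal Z$.

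*Step 4: the trace.* The top cohomology of $[\mathcal P_g/C_K(g)]$ is the space of $C_K(g)$-coinvariants of $\mathcal H^{2m}(\mathcal K)_g$, with Tate twist $\dim C_K(g)$. Classes in $D$ that are not $F$-stable contribute nothing to the trace. Over the other classes, Lemma 5.2(b) shows that Frobenius permutes our summands according to its action on the orbits $\mathcal Z$.

If $\mathcal Z$ is $F$-stable, Lang's theorem gives a point $(g,xL)\in\mathcal Z^F$ with $x\in G^F$. By Lemma 5.2(b), Frobenius acts on the corresponding summand as $\eta_{{}^xL}(g)$ times its natural action on $H^*_c([\mathcal Z/K],\mathcal F)$.

This sign is $(-1)^{\dim\mathfrak e^z}$, where $z=x^{-1}g_sx\in S$, so it is constant on $\mathcal Z^F$. Applying the trace formula to each $[\mathcal Z/K]$ shows that the first term of (4.1) equals (5.2). ∎

## 6. Proof of Theorem B

By Lemma 4.2, it suffices to prove that $\Delta_1^G(L,\gamma)=0$ for unipotently supported $\gamma$. We use lexicographic induction on $(\dim G,\dim L)$, for all $F$ and $\theta$ at once. The case $L=G$ is trivial.

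Lusztig induction and restriction commute with restriction of class functions to $G'=[G,G]$ and its Levi subgroups [Bo06, §10]. Also $G^F/L^F=G'^F/(L\cap G')^F$, and adaptedness and signs are the same in $G$ and $G'$. So we may assume that $G$ is semisimple. Since $\Delta_1$ does not depend on $K$, we take $K=(G^\theta)^\circ$.

By Lemma 4.4, we may replace $F$ by $F^r$ for a large prime $r$. We claim that for large $r$ there is a generic character $\chi$ of $S^{F^r}$ that is trivial on $Z(G)\cap S^{F^r}$.

Let $X_*(S)$ be the cocharacter lattice. Choose a nonzero cocharacter $y$ of each of the finitely many tori in the definition of genericity. Under the isomorphism $S^{F^r}\cong X_*(S)/(F^r-1)X_*(S)$, the system $y^*\mathcal L_\chi$ is trivial exactly when $\chi(y)=1$. The order of $y$ in this quotient tends to infinity with $r$, because $F^r-1$ expands a suitable norm by a factor of at least $q^r-1$. Since $Z(G)$ is finite, the proportion of characters trivial on $Z(G)\cap S^{F^r}$ that kill one of the chosen $y$ tends to zero. This proves the claim.

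We may thus assume that (C3) and (C4) hold and that such a $\chi$ exists. By (C4), Lemma 4.3 and the induction hypothesis, we may assume that $\gamma$ is the characteristic function of a cuspidal pair of $L$. Let $f(zv)=\chi(z)\gamma(v)$ as in §5. Proposition 5.1 gives
$$\sum_s\Delta^G_s(L,f)=0.$$
For noncentral $s$, the term vanishes by Lemma 4.2 and induction. For central $s$, it equals $\Delta_1^G(L,d_sf)$. Here $d_sf=\gamma$ if $s\in S$, and $d_sf=0$ otherwise. Hence
$$|(Z(G)\cap S\cap K)^F|\cdot\Delta_1^G(L,\gamma)=0.$$
This completes the induction and proves Theorem B. ∎
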